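\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\Aff{\mathbb{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\ppp{\mathfrak{p}}
\newcommand\mmm{\mathfrak{m}}
\newcommand\ddd{\mathfrak{d}}
\newcommand\vd{\mathbf{d}}
\DeclareMathOperator{\N}{\mathfrak{N}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Counting rational points on quadric bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the lower bound in Manin's conjecture, outside an arbitrary thin set, for smooth quadric bundles of relative dimension at least two with non-empty discriminant over split toric varieties, and for all their blow-ups. The number field and the degree of the discriminant are arbitrary.
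\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective and geometrically integral variety over a number field $K$, and let $H$ be an anticanonical height on $X$. For $\Omega\subset X(K)$ and $B\geq 1$ put
\[
N(X,\Omega,B):=\sharp\{x\in X(K)\smallsetminus\Omega : H(x)\leq B\}.
\]
Suppose that $X$ is a Fano variety with a rational point, and write $\rho_X$ for the rank of $\Pic X$. In the form given to it by Peyre \cite{Pey95,Pey03}, the conjecture of Manin \cite{FMT} asserts that
\begin{equation}\label{eq:manin}
N(X,\Omega,B)\sim cB(\log B)^{\rho_X-1}
\end{equation}
for some thin set $\Omega$ and some $c>0$. Our subject is the lower bound in \eqref{eq:manin} for \emph{quadric bundles}, by which we mean divisors of relative degree two in projective bundles. The basic examples are the hypersurfaces of bidegree $(d,2)$ in $\PP^m\times\PP^{n+1}$, which are Fano for $1\leq d\leq m$.

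In small dimension, work on these hypersurfaces has concentrated on the case $d=1$ over $\QQ$, where the second projection has linear fibres. Le Boudec \cite{LB} found the order of magnitude for $\sum x_iy_i^2=0$ in $\PP^2\times\PP^2$, and Browning and Heath-Brown \cite{BHB} proved \eqref{eq:manin} for the same equation in $\PP^3\times\PP^3$. Bonolis, Browning and Huang \cite{BBH} treated certain threefolds in $\PP^1\times\PP^3$, and Browning and Verzobio \cite{BV} recently obtained the upper bound $B^{18/17+\epsilon}$ for certain fourfolds in $\PP^2\times\PP^3$. For $d\geq 2$ the circle method gives \eqref{eq:manin} when both factors are large. Schindler \cite{Sch} needs a number of variables exponential in the bidegree, and for bidegree $(2,2)$ Browning and Hu \cite{BH} need about $35$ variables in each factor. Diagonal equations require fewer \cite{BB}.

Lower bounds of the right order are known in much greater generality for surfaces. After the work of Slater and Swinnerton-Dyer \cite{SSD} over $\QQ$, Frei and Sofos \cite{FS} dealt with cubic surfaces containing two skew lines over any number field. Frei, Loughran and Sofos \cite{FLS} then dealt with conic bundle surfaces of complexity at most three. The results of Frei and Loughran \cite{FL} on conic bundles of higher dimension concern heights other than the anticanonical one.

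We prove the lower bound for quadric bundles as soon as the fibres have dimension two, with no condition on the degree or on the dimension of the base.

\begin{theorem}\label{thm:bundles}
Let $Y$ be a smooth projective split toric variety over $K$, and let $X\to Y$ be a quadric bundle of relative dimension $n\geq 2$, with $X$ smooth and geometrically integral. If $n=2$, assume that the discriminant divisor is not empty. If $X$ has points in every completion of $K$, then for every thin set $\Omega\subset X(K)$ we have
\begin{equation}\label{eq:lower}
N(X,\Omega,B)\gg B(\log B)^{\rho_X-1}\qquad(B\to\infty).
\end{equation}
\end{theorem}

This covers every smooth Fano hypersurface of bidegree $(d,2)$ in $\PP^m\times\PP^{n+1}$ with $n\geq 2$. In bidegree $(2,2)$ the only Fano hypersurfaces left out are the threefolds in $\PP^2\times\PP^2$. The fourfolds in $\PP^2\times\PP^3$, whose very general complex member is not stably rational \cite{HPT}, are included. Further examples are the double covers of $\PP^m\times\PP^n$, $n\geq2$, branched in a smooth divisor of bidegree $(2d,2)$, and the blow-ups of smooth cubic hypersurfaces along linear subspaces of dimension at least two. We make no claim about upper bounds.

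Theorem \ref{thm:bundles} follows from a statement in which only the generic fibre is prescribed, and in which $\rho_X-\rho_Y$ may be arbitrarily large. Following \cite{Sko}, a scheme over a field is \emph{split} if it has a non-empty geometrically integral open subscheme.

\begin{theorem}\label{thm:general}
Let $\pi:X\to Y$ be a surjective morphism from a smooth, projective and geometrically integral variety to a smooth projective split toric variety over $K$. Suppose that the generic fibre has a birational morphism onto a smooth hypersurface $F\subset\PP^{n+1}_{K(Y)}$ of degree $e$, and that one of the following holds.
\begin{itemize}
\item[(a)] $e=2$ and $n\geq 3$.
\item[(b)] $e=n=2$, the discriminant of $F$ is not a square in $\overline K(Y)$, and the fibres of $\pi$ over points of codimension one are split.
\item[(c)] $K=\QQ$, $e\geq3$, $n+2>(e-1)2^e$, and the fibres of $\pi$ over points of codimension one are split.
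\end{itemize}
If $X$ has points in every completion of $K$, then \eqref{eq:lower} holds for every thin set $\Omega$.
\end{theorem}

The hypotheses are preserved by blowing up smooth centres, and $Y$ may be a point. We do not assume that $X$ is Fano, so the left side of \eqref{eq:lower} is allowed to be infinite.

To deduce Theorem \ref{thm:bundles}, complete $Y$ at a point of codimension one with uniformiser $\varpi$. Write the equation of $X$ as $f_0+\varpi f_1+\cdots$, with forms $f_i$ over the residue field. Since $X$ is smooth and integral, $f_0\neq0$ and $f_1$ vanishes at no singular point of the fibre $f_0=0$. This fibre therefore has finitely many singular points, so it is geometrically integral. If it is a singular quadric surface, then $f_1$ does not vanish at its vertex. The discriminant then has a simple zero and is not a square in $\overline K(Y)$. The same argument, with (c), proves \eqref{eq:lower} for all smooth, everywhere locally soluble hypersurfaces of bidegree $(d,e)$ in $\PP^m_\QQ\times\PP^{n+1}_\QQ$ with $n+2>(e-1)2^e$, whatever $d$ and $m$ may be.

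We use the strategy applied to conics in \cite{FS,FLS}: count points uniformly on the fibres of height at most $B^\delta$, and add up their Peyre constants. In those papers the constants are computed from equations and lead to divisor sums of binary forms. Here there may be multiple components, divisors lying over subvarieties of large codimension, and horizontal exceptional divisors, and each must produce a logarithm. We treat them all in the same way. We prescribe the small primes at which a point meets each such divisor, and we evaluate the resulting average over the base by integration on $X$. The other primes are controlled by Ekedahl's sieve \cite{Eke}, as in the work of Bright, Browning and Loughran \cite{BBL} on local solubility in families.

Section \ref{sec:prelim} contains the uniform count. In Section \ref{sec:covering} we apply it to the fibres of $\pi$, and in Section \ref{sec:proof} we sum over the base. From Section \ref{sec:covering} on, implied constants may depend on $K$, $\pi$, $H$ and $\Omega$.

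\section{Preliminaries}\label{sec:prelim}

For a place $v$ of $K$, let $|\cdot|_v$ be the modulus of $K_v$, so that the product formula holds. For finite $v$ we write $\OO_v$, $\ppp_v$, $\FF_v$ and $q_v$ for the valuation ring, the prime ideal, the residue field and its cardinality, and we give $\OO_v$ volume $1$. The norm of an ideal is denoted by $\N$. We let $\|\cdot\|_v$ be the maximum norm if $v$ is finite, and the $[K_v:\RR]$-th power of the Euclidean norm otherwise. The \emph{size} of a tuple $(c_i)$ of elements of $K$, such as a polynomial or a matrix, is $\prod_v\max_i\{1,|c_i|_v\}$.

Let $K$, $n$ and $e$ be as in (a), (b) or (c), and put $a:=n+2-e$. In this section $F\subset\PP^{n+1}_K$ is a smooth hypersurface $f=0$ of degree $e$. The residue isomorphism $\omega_F\cong\OO(-a)$ and the norm $\|\cdot\|_v$ define a metric on $\omega_F$, and hence a measure $\mu_v$ on $F(K_v)$. On the chart $x_0=1$,
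\[
d\mu_v=\frac{dx_1\cdots dx_n}{|\partial f/\partial x_{n+1}|_v\,\|x\|_v^a}.
\]
If $n=2$, we assume that the discriminant of $f$ is not a square and let $\chi$ be the associated quadratic character. If $n\geq 3$, we put $\chi(v)=0$ for all $v$, so that $L(s,\chi)=1$. Let $\lambda_v:=(1-1/q_v)(1-\chi(v)/q_v)$ for finite $v$, and $\lambda_v:=1$ otherwise.

Fix a non-zero smooth function $\psi:\RR\to[0,1]$ supported in $[1/2,1]$. For each archimedean $v$ fix a set $\mathcal F_v$ of smooth functions on $\PP^{n+1}(K_v)$ whose derivatives of each order are uniformly bounded. A \emph{weight of level $\mmm$}, for a non-zero ideal $\mmm\subset\OO_K$, is a collection of functions $\phi_v:F(K_v)\to[0,1]$ and $h_v:F(K_v)\to\RR_{>0}$ with the following properties.
\begin{itemize}
\item If $v$ is archimedean, then $h_v=1$ and $\phi_v$ is the restriction of an element of $\mathcal F_v$.
\item If $v\mid\mmm$, then $\phi_v(x)$ and $h_v(x)$ depend only on the image of $x$ in $\PP^{n+1}(\OO_v/\mmm)$, and $|\mmm|_v\leq h_v\leq|\mmm|_v^{-1}$.
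\item At all other places $\phi_v=h_v=1$.
\end{itemize}
We put $\phi:=\prod_v\phi_v$ and $H_h(x):=\prod_vh_v(x)\|x\|_v^a$.

\begin{lemma}\label{lem:uniform}
There are constants $c,\gamma>0$ and $\beta\in(0,1)$, and for each $f$ a set $F'\subset F(K)$, with the following property. Let $R\geq2$, let $f$ have size at most $R$, and let $\N\mmm\leq R$. Then for every weight of level $\mmm$ and every $B>0$,
\[
\sum_{x\in F'}\phi(x)\psi\Big(\frac{H_h(x)}{B}\Big)
=cB\,L(1,\chi)\prod_v\lambda_v\int_{F(K_v)}\frac{\phi_v}{h_v}\,d\mu_v+O(R^\gamma B^{1-\beta}).
\]
All constants depend only on $K,n,e,\psi$ and the $\mathcal F_v$.
\end{lemma}

For quadrics over $\QQ$, related uniform estimates come from the circle method \cite{BHB,Kum}. We follow instead the method of Chambert-Loir and Tschinkel \cite{CLT} for compactifications of vector groups, keeping track of the dependence on $f$.

\begin{proof}
On splitting into at most $R^{n+2}$ classes modulo $\mmm$ and rescaling $B$, we may assume that $h_v=1$ for all $v$ and that the finite part of $\phi$ is the indicator function of one class.

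\emph{The case $e=2$.} If $F(K)=\emptyset$, the sum and the main term both vanish, by the Hasse--Minkowski theorem. Otherwise $f$ has a non-trivial zero of size $R^{O(1)}$, by the version of Cassels's bound in \cite{Rag}. Linear algebra then gives an invertible matrix $g$ such that
\[
f(g(x_0,w,x_{n+1}))=x_0x_{n+1}-b(w),\qquad b(w)=b_1w_1^2+\dots+b_nw_n^2,
\]
where $b_i\in\OO_K\smallsetminus\{0\}$, and $g$, $g^{-1}$ and $b$ have size $R^{O(1)}$. Put $\iota(w):=g(1,w,b(w))$ and $F':=\iota(K^n)$. Let $\Sigma$ consist of the archimedean places, the places dividing $2\mmm b_1\cdots b_n$ or the different, and those with $g\notin\mathrm{GL}_{n+2}(\OO_v)$. Define
\[
\Phi_v(w,s):=\phi_v(\iota(w))\|\iota(w)\|_v^{-s},\qquad \Phi:=\prod_v\Phi_v,\qquad \mathcal Z(s):=\sum_{w\in K^n}\Phi(w,s).
\]
For $\Re s>n+2$ this series and its adelic translates converge absolutely and locally uniformly. We estimate the Fourier transforms $\widehat\Phi(\nu,s)$, for $\nu\in K^n$, in the strip $n-\frac14\leq\Re s\leq n+3$.

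With $\kappa_v:=\max_i\{1,|2b_i|_v^{-1}\}$, we have for $t\geq 1$
\begin{equation}\label{eq:volume}
\vol\{w\in K_v^n:\|w\|_v\leq t,\ |b(w)|_v\leq t\}\ll\kappa_vt^{n-1}\log 2t.
\end{equation}
Indeed, the map $w_i\mapsto b(w)$ is at most two-to-one and has derivative $2b_iw_i$. So the part of the set on which $w_i$ is the largest coordinate and $t'\leq|w_i|_v\leq 2t'$ has volume $\ll\kappa_vt'^{\,n-2}t$. By \eqref{eq:volume}, all local transforms converge absolutely in the strip.

We have $\iota(w+w')=gu(w')g^{-1}\iota(w)$, where $u$ is a unipotent representation whose entries are polynomials over $\OO_K$. Hence there is an ideal $\mathfrak n$, supported on $\Sigma$ and of norm $R^{O(1)}$, such that $\Phi_v$ is invariant under translation by $\mathfrak n\OO_v^n$ for every finite $v$. After multiplying $\mathfrak n$ by the different, $\widehat\Phi(\nu,s)$ vanishes unless the coordinates of $\nu$ lie in $\mathfrak n^{-1}$. At an archimedean place, the same identity shows that the derivatives of $\Phi_v$ of order $k$ are $\ll_kR^{O(k)}|s|^k\|\iota(w)\|_v^{-\Re s}$. Integration by parts and \eqref{eq:volume} give
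\begin{equation}\label{eq:bad}
\prod_{v\in\Sigma}|\widehat\Phi_v(\nu,s)|\ll_kR^{O_k(1)}|s|^k(1+|\nu|)^{-k},
\end{equation}
where $|\cdot|$ is a norm on $(K\otimes\RR)^n$.

Now let $v\notin\Sigma$. Then $\|\iota(w)\|_v=1$ exactly for $w\in\OO_v^n$. The set where $\|\iota(w)\|_v=q_v$ is a union of cosets of $\OO_v^n$, one for each non-trivial zero of $b$ in $\FF_v^n$. Let $M_\nu$ be the number of points of $\PP^{n-1}(\FF_v)$ with $b(w)=\nu\cdot w=0$. Summing the additive character along lines, and using \eqref{eq:volume} for the remaining $w$, we find that
\[
\widehat\Phi_v(\nu,s)=1+(q_vM_\nu-M_0)q_v^{-s}+O(q_v^{-5/4}).
\]
Here $M_0=q_v^{n-2}+O(q_v^{n-3})$ if $n\geq3$, and $M_0=1+\chi(v)$ if $n=2$. Thus $\widehat\Phi(0,s)$ is the product of $\zeta_K(s-n+1)L(s-n+1,\chi)$ and an absolutely convergent Euler product bounded by $R^{O(1)}$.

Suppose that $\nu\neq0$. If $n\geq3$, then $M_\nu\ll q_v^{n-3}$ unless $\nu\equiv0\bmod\ppp_v$. If $n=2$, then $M_\nu=0$ unless $\ppp_v$ divides $b(\nu_2,-\nu_1)$, and this number is non-zero because $b$ is anisotropic over $K$. So $\widehat\Phi_v(\nu,s)=1+O(q_v^{-5/4})$, except at the divisors of an ideal of norm $(R(1+|\nu|))^{O(1)}$, where it is $O(1)$. Taking $k$ large in \eqref{eq:bad}, we see that $\sum_{\nu\neq0}\widehat\Phi(\nu,s)$ is absolutely convergent, holomorphic and $\ll(R|s|)^{O(1)}$ in the strip.

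By Poisson summation and the convexity bound, $\mathcal Z(s)$ continues to the strip with at most a simple pole at $s=n$, and is $\ll(R|s|)^{O(1)}$ away from this point. Since $\iota^*\mu_v=|\det g|_v\|\iota(w)\|_v^{-n}dw$, the product formula shows that the residue is a fixed positive multiple of $L(1,\chi)\prod_v\lambda_v\int\phi_v\,d\mu_v$. Mellin inversion proves the lemma with $\beta=1/(4n)$.

\emph{The case $e\geq3$.} We take $F':=F(\QQ)$ and use the uniform version of Birch's theorem \cite{Bir} due to van Ittersum \cite[Theorem 2.15]{vI}. It concerns an integer polynomial of degree $e$ in $n+2>(e-1)2^e$ variables, with non-singular leading form and coefficients bounded by $A\geq 2$. For any box $\mathcal C\subset[-1,1]^{n+2}$, the number of its integer zeros in $P\mathcal C$ is the Hardy--Littlewood main term plus $O(A^{O(1)}P^{a-\delta_0})$. Here $\delta_0\in(0,1)$ and the implied constants depend only on $n$ and $e$. The singular series and integral are $\ll A^{O(1)}$ \cite[Lemma 2.10, Corollary 2.13]{vI}.

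By the product formula we may clear the denominators of $f$. Write $\mmm=m\ZZ$ and $\Psi(x):=\phi_\infty(x)\psi(\|x\|_\infty^a)$. We apply the theorem to $f(x^*+mz)$, where $x^*$ is a reduced representative of a primitive vector modulo $m$. Partial summation gives
\[
\sum_{\substack{x\equiv x^*\bmod m\\ f(x)=0}}\Psi(x/P)=P^a\sigma_\infty(\Psi)\prod_p\sigma_p(x^*)+O(R^{O(1)}P^{a-\delta_0}),
\]
with the usual local densities. This holds for all $P>0$, being trivial for $P\leq m$. The densities are unchanged when $x^*$ is multiplied by a unit modulo $m$. Since $a-\delta_0>1$, M\"obius inversion gives the same formula for primitive $x$, with the densities of primitive solutions. Summed over the $x^*$ in our projective class, these densities are $(1-1/p)\int\phi_p\,d\mu_p$, while $\sigma_\infty(\Psi)$ is a fixed positive multiple of $\int\phi_\infty\,d\mu_\infty$; see \cite[\S5]{Pey95}. It remains to take $P=B^{1/a}$.
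\end{proof}

For quadric surfaces we also need the following standard estimate.

\begin{lemma}\label{lem:L}
Let $A\geq1$ and $M\geq3$. With at most one exception, every non-trivial quadratic character $\chi$ of $K$ whose conductor has norm at most $M^A$ satisfies
\[
L(1,\chi)\gg_{A,K}\exp\Big(\sum_{q_v\leq M}\frac{\chi(v)}{q_v}\Big).
\]
\end{lemma}

\begin{proof}
The zeta function of a number field $E\neq\QQ$ has at most one zero, counted with multiplicity, within distance $1/(4\log|\mathrm{disc}\,E|)$ of $1$ \cite[Lemma 3]{Sta}. Apply this to the biquadratic extension of $K$ defined by two of our characters. It follows that, with at most one exception, all zeros $\varrho$ of $L(s,\chi)$ satisfy $|1-\varrho|\gg1/\log M$.

For $1\leq s\leq s_1:=1+1/\log M$ we then have $\Re(s-\varrho)^{-1}\ll\Re(s_1-\varrho)^{-1}$. The Hadamard factorisation gives
\[
\frac{L'}{L}(s,\chi)=\sum_\varrho\Re\frac1{s-\varrho}+O(\log M),
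\]
where the sum is over the non-trivial zeros. The left side is $O(\log M)$ at $s_1$, and hence on $[1,s_1]$. So $L(1,\chi)\asymp L(s_1,\chi)$, and the Euler product at $s_1$ gives the result.
\end{proof}

\section{Covering the variety with hypersurfaces}\label{sec:covering}

Let $\pi:X\to Y$ be as in Theorem \ref{thm:general}, and let $f$ be an equation of $F$. Choose a dense open subset $U$ of the torus of $Y$, with complement a reduced divisor $D$, such that $f$ defines a smooth family $F_U\subset U\times\PP^{n+1}$ and the given birational morphism extends to $\pi^{-1}(U)\to F_U$. Let $W$ be the largest open set on which this morphism is an isomorphism. We regard $W$ as a subset of both $X$ and $F_U$. Since $F_U$ is smooth, $X\smallsetminus W$ is a divisor. After shrinking $U$, the set $F_U\smallsetminus W$ has codimension at least two in every fibre $F_y$.

For each component $D_j$ of $D$, choose a component $C_j$ of $\pi^*D_j$ that has multiplicity one and dominates $D_j$ with geometrically integral generic fibre. In cases (b) and (c) this is possible by hypothesis.

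In case (a) it follows from an argument of Skorobogatov \cite{Sko}, which we recall. Let $\varpi$ be a uniformiser at $D_j$. As $n+2\geq5$, we may diagonalise and scale $f$ so that its reduction modulo $\varpi$ has rank at least three. The generic point of this reduction defines a discrete valuation ring of $K(X)$ with uniformiser $\varpi$, in whose residue field $K(D_j)$ is algebraically closed. Let $\xi\in X$ be its centre. Then $\varpi$ is not in the square of the maximal ideal of $\OO_{X,\xi}$, so $\OO_{X,\xi}/\varpi$ is regular. Thus $\xi$ lies on a single component $C_j$, of multiplicity one. By normality, the algebraic closure of $K(D_j)$ in $K(C_j)$ lies in $\OO_{X,\xi}/\varpi$. It therefore embeds in the residue field of the valuation, and equals $K(D_j)$.

Let $E_1,\dots,E_r$ be the components of $X\smallsetminus W$ other than the $C_j$. We claim that
\begin{equation}\label{eq:picard}
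\rho_X\leq\rho_Y+r+1.
\end{equation}
The group $\Pic F$ has rank one, by the Lefschetz theorem if $n\geq3$ and by the condition on the discriminant if $n=2$. So $\Pic X\otimes\QQ$ is spanned by one class, the $E_i$, and the prime divisors that do not dominate $Y$. Since $W\to U$ is smooth with geometrically integral fibres, each of the latter is either some $E_i$, or the pull-back of a prime divisor of $Y$ minus a combination of the $E_i$. This proves \eqref{eq:picard}.

Let $V$ be the smooth locus of $\pi$ with the $E_i$ removed. Over $U$ it equals $W$, and its fibre over the generic point of each $D_j$ is geometrically integral. Hence all fibres of $V\to Y$ are geometrically integral outside a closed set $Z\subset D$ of codimension at least two in $Y$. Finally, let $E_i^\circ\subset E_i$ be a smooth dense open subset that meets no other component of $X\smallsetminus W$.

We spread out these objects, with the stated properties, over the ring $\OO_S$ of $S$-integers, and keep the same letters for the models. Here $S$ is a finite set of places containing those above $2$ and $\infty$. We may assume that $H$ comes from an adelic metric on $\omega_X$ given by the model outside $S$. We choose such a metric on $\omega_Y$ too, with anticanonical height $H_Y$. Let $\tau_{X,v}$ and $\tau_{Y,v}$ be the associated measures. For $v\notin S$, every residue class modulo $\ppp_v^k$ in $X(\OO_v)$ has mass $q_v^{-k\dim X}$, and similarly for $Y$.

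On $W(K_v)$, the metric of $\omega_X\otimes\pi^*\omega_Y^{-1}$ is a positive continuous function $\ell_v$ times the residue metric of Section \ref{sec:prelim}. Writing $y=\pi(x)$, and $\mu_{y,v}$ for the measure on $F_y(K_v)$, we have on $W$
\begin{equation}\label{eq:fubini}
H(x)=H_Y(y)\prod_v\ell_v(x)\|x\|_v^a,\qquad d\tau_{X,v}=\ell_v^{-1}\,d\mu_{y,v}\,d\tau_{Y,v}.
\end{equation}
If $v\notin S$ and $y\in U(\OO_v)$, then $\ell_v(x)$ is the absolute value of the Jacobian of $\pi^{-1}(U)\to F_U$, so $\ell_v(x)\leq1$.

For $v\notin S$ put $A_{0,v}:=V(\OO_v)\cap W(K_v)$. For $1\leq i\leq r$, let $A_{i,v}$ be the set of points of $X(\OO_v)$ that reduce into $E_i^\circ$ and meet $E_i$ with multiplicity one. These $r+1$ subsets of $W(K_v)$ are disjoint. For $y\in U(K_v)$, let $m_v(y)$ be the intersection multiplicity of $y$ with $D$, and put
\[
\sigma_{i,v}(y):=\int_{A_{i,v}\cap F_y(K_v)}\ell_v^{-1}\,d\mu_{y,v}.
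\]
The next lemma compares two models of $W$, in the manner of \cite{Sil}. It allows us to use the sets $A_{i,v}$ in Lemma \ref{lem:uniform}.

\begin{lemma}[The level]\label{lem:level}
There is an integer $C\geq1$ with the following property. Let $v\notin S$, $0\leq i\leq r$ and $x\in A_{i,v}$, and put $k:=C(1+m_v(\pi(x)))$. Then $q_v^{-k}\leq\ell_v(x)\leq q_v^k$. If $x'\in F_U(K_v)$ is congruent to $x$ modulo $\ppp_v^k$ in $Y\times\PP^{n+1}$, then $x'\in A_{i,v}$ and $\ell_v(x')=\ell_v(x)$.
\end{lemma}

\begin{proof}
Working over $\OO_S$, let $\overline F$ be the closure of $F_U$ in $Y\times\PP^{n+1}$, and let $\Gamma$ be the closure of $W$ in $X\times\overline F$. Both projections from $\Gamma$ are isomorphisms over $W$. Let $\mathcal J$ be the pull-back to $\Gamma$ of the ideal of $\sum C_j+\sum E_i$. Since $\sum C_j\leq\pi^*D$, its valuation at $x$ is at most $t:=1+m_v(\pi(x))$.

As $\mathcal J$ cuts out $\Gamma\smallsetminus W$ and our schemes are noetherian, there is an integer $C_1\geq1$ for which the following three statements hold.
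\begin{itemize}
\item The pull-back to $\Gamma$ of the ideal of $\overline F\smallsetminus W$ contains $\mathcal J^{C_1}$.
\item On $\Gamma\times\Gamma$ we have $\mathrm{pr}_1^*\mathcal J^{C_1}\cdot\mathcal I_1\subset\mathcal I_2$, where $\mathcal I_1$ is the ideal of the diagonal and $\mathcal I_2$ that of $\Gamma\times_{\overline F}\Gamma$. Indeed, these ideals agree on $W\times\Gamma$.
\item Cover $\Gamma$ by finitely many affine opens on which $\mathcal J=(j)$ is principal and both $\omega_X\otimes\pi^*\omega_Y^{-1}$ and $\OO(-a)$ are trivial. On each of them the isomorphism between these bundles over $W$ is given by a function $\vartheta$, with $\ell_v=|\vartheta|_v$, and $j^{C_1}\vartheta^{\pm1}$ is regular.
\end{itemize}
Take $C:=3C_1+2$. The third statement gives the bounds for $\ell_v(x)$. By the first, $x'$ lies in $W(K_v)$, so it extends to a point of $\Gamma(\OO_v)$. By the second, $x'\equiv x$ in $\Gamma$ modulo $\ppp_v^{(2C_1+2)t}$. In particular $x'\equiv x\bmod\ppp_v^2$ in $X$, whence $x'\in A_{i,v}$. The functions $j$ and $j^{C_1}\vartheta$ have valuation at most $2C_1t$ at $x$, so they have the same valuations at $x'$.
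\end{proof}

Let $K_i$ be the algebraic closure of $K$ in $K(E_i)$, and let $c_i(v)$ be the number of places of $K_i$ of relative degree one above $v$. For $y\in U(K)$ we write $\chi_y$ and $\lambda_{y,v}$ for the quantities attached to $F_y$ in Section \ref{sec:prelim}.

\begin{lemma}[The non-archimedean densities]\label{lem:densities}
After increasing $C$, the following hold for all $v\notin S$.
\begin{itemize}
\item[(i)] For $i\geq1$ the function $\sigma_{i,v}$, extended by zero to $Y(\OO_v)$, is constant on residue classes modulo $\ppp_v^C$, and
\[
\int\sigma_{i,v}\,d\tau_{Y,v}=\tau_{X,v}(A_{i,v})=\frac{c_i(v)}{q_v}+O(q_v^{-3/2}).
\]
\item[(ii)] If $y\in U(K)$ does not reduce into $Z$ at $v$, then $\sigma_{0,v}(y)=1+O(q_v^{-1/2})$.
\item[(iii)] If $y\in U(K)$ and $m_v(y)=0$, then
\[
\lambda_{y,v}\,\mu_{y,v}(F_y(K_v))=1+O(q_v^{-3/2}),\qquad \mu_{y,v}(F_y(K_v)\smallsetminus A_{0,v})\ll q_v^{-2}.
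\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The set $A_{i,v}$ is compact and open in $W(K_v)$. By \eqref{eq:fubini}, $\sigma_{i,v}$ is the continuous density of the push-forward of $\tau_{X,v}|_{A_{i,v}}$. The total mass is
\[
(1-1/q_v)\,q_v^{-\dim X}\,\sharp E_i^\circ(\FF_v),
\]
to which we apply the Lang--Weil estimate.

Since $\pi$ is smooth on $W$, the ideal of maximal minors of $d\pi$ contains a fixed power, say the $C_2$-th, of the ideal of $X\smallsetminus W$. In local coordinates at $x\in A_{i,v}$, the image of $d\pi$ is therefore a lattice $\mathcal M\supset\ppp_v^{C_2}\OO_v^{\dim Y}$. Let $\varpi$ be a uniformiser of $\OO_v$ and $k:=C_2+2$. The map
\[
z\mapsto\varpi^{-k}\big(\pi(x+\varpi^kz)-\pi(x)\big)
\]
is a power series with coefficients in $\mathcal M$, and modulo $\varpi\mathcal M$ it is a surjective linear map. By Hensel's lemma it sends Haar measure to Haar measure. Thus each residue class modulo $\ppp_v^k$ in $A_{i,v}$ contributes a density that is constant on classes modulo $\ppp_v^{k+C_2}$.

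(ii) As $V\to Y$ is smooth, $\sigma_{0,v}(y)=q_v^{-n}\sharp V_y(\FF_v)$. The Lang--Weil estimate applies uniformly to the fibres outside $Z$.

(iii) The two measures are $q_v^{-n}\sharp F_y(\FF_v)$ and $q_v^{-n}\sharp(F_y\smallsetminus W)(\FF_v)$. The second is $O(q_v^{-2})$ by the choice of $U$. The first is $1+q_v^{-1}+O(q_v^{-3/2})$ if $n\geq3$, by Deligne's theorem, and $1+(1+\chi_y(v))q_v^{-1}+q_v^{-2}$ if $n=2$.
\end{proof}

The implied constants in this lemma, and in the counts over $\FF_v$ in Section \ref{sec:proof}, remain valid when $S$ is enlarged. We add to $S$ all places with $q_v\leq Q$, where $Q$ is sufficiently large in terms of these constants. By \cite[Theorem 3.5.3]{Ser} we may enlarge $S$ further, so that the thin set $\Omega$ is not dense in $\prod_{v\in S}X(K_v)$. The set $S$ is now fixed.

Each $W(K_v)$ is non-empty and dense in $X(K_v)$. So for $v\in S$ there are non-zero compactly supported functions $\omega_v:W(K_v)\to[0,1]$, smooth at archimedean places and locally constant at finite ones, whose product vanishes on $\Omega$. Choose compact sets $N_v\subset U(K_v)$ with non-empty interior such that
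\begin{equation}\label{eq:S}
\int_{F_y(K_v)}\omega_v\,d\mu_{y,v}\gg1\qquad(v\in S,\ y\in N_v).
\end{equation}

From now on, $\vd=(\ddd_1,\dots,\ddd_r)$ denotes a tuple of ideals whose product $\ddd$ is squarefree and prime to $S$. For $v\notin S$ put $i(v):=i$ if $v\mid\ddd_i$. If $v\nmid\ddd$, put $i(v):=0$ and call $v$ \emph{free}. Let
\[
\sigma_\vd(y):=\prod_{v\mid\ddd}\sigma_{i(v),v}(y),\qquad
\tau(\vd):=\prod_{v\mid\ddd}\tau_{X,v}(A_{i(v),v}),\qquad
\varphi^*(\ddd):=\prod_{v\mid\ddd}\Big(1-\frac1{q_v}\Big).
\]
Let $\Lambda\geq1$ be a constant, to be fixed in Lemma \ref{lem:lattice}. We call $y\in U(K)$ \emph{good for $\vd$} if
\begin{itemize}
\item[(G1)] $y\in N_v$ for all $v\in S$;
\item[(G2)] $y$ does not reduce into $Z$ at any free place;
\item[(G3)] the sum of $q_v^{-1/2}$ over the free places with $m_v(y)>0$ is at most $\Lambda$;
\item[(G4)] in case (b), $\chi_y$ is non-trivial and $L(1,\chi_y)\prod_{v\mid\ddd}(1-\chi_y(v)/q_v)\geq1/\Lambda$.
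\end{itemize}
Fix a projective embedding of $Y$, and let $\mathrm{ht}$ be the resulting exponential height. For $z\geq2$, let $N_{\vd,z}(y,B)$ be the number of $x\in W(K)\smallsetminus\Omega$ above $y$ such that $H(x)\leq B$ and $x\in A_{i(v),v}$ for all $v\notin S$ with $q_v\leq z$.

\begin{lemma}[Counting on a good fibre]\label{lem:fibre}
There is a constant $c_\Lambda>0$ such that, if $y$ is good for $\vd$ and $\mathrm{ht}(y),\N\ddd\leq z$, then
\[
N_{\vd,z}(y,B)\geq c_\Lambda\frac{\varphi^*(\ddd)\sigma_\vd(y)}{H_Y(y)}B-O(z^{O(1)}B^{1-\beta}).
\]
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of $v\notin S$ with $v\mid\ddd$ or $m_v(y)>0$. We define a weight on $F_y$. For $v\in S$ take $\phi_v=\omega_v$ and $h_v=1$. For $v\in\mathcal P$, let $\phi_v$ be the indicator function of $A_{i(v),v}$, and let $h_v$ equal $\ell_v$ on this set and $1$ elsewhere. At the other places take $\phi_v=h_v=1$.

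Since $y$ lies in the compact sets $N_v$, the functions at the places of $S$ have bounded derivatives or bounded level. Both $\prod_{v\notin S}q_v^{m_v(y)}$ and the size of the equation of $F_y$ are at most $z^{O(1)}$. By Lemma \ref{lem:level}, we may therefore apply Lemma \ref{lem:uniform} with $R=z^{O(1)}$.

A rational point with $\phi(x)>0$ lies in $W(K)\smallsetminus\Omega$. It has $\ell_v(x)\ll1$ for $v\in S$, and $\ell_v(x)\leq1$ for $v\notin S\cup\mathcal P$. So \eqref{eq:fubini} gives $H(x)\leq C_0H_Y(y)H_h(x)$ for a constant $C_0$. We apply Lemma \ref{lem:uniform} with $B':=B/(C_0H_Y(y))$ in place of $B$. The error term is $O(z^{O(1)}B^{1-\beta})$. The main term is $cB'\mathfrak S$, where, by \eqref{eq:S} and Lemma \ref{lem:densities}(iii),
\[
\mathfrak S\gg L(1,\chi_y)\prod_{v\in\mathcal P}\lambda_{y,v}\,\sigma_{i(v),v}(y).
\]
By (G2) and Lemma \ref{lem:densities}(ii), the factor at a free place is $1+O(q_v^{-1/2})$, and it is at least $1/2$ since $Q$ is large. Now (G3) and (G4) give $\mathfrak S\gg_\Lambda\varphi^*(\ddd)\sigma_\vd(y)$.

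We must still remove the points that lie outside $A_{0,v}$ for some $v\notin S\cup\mathcal P$ with $q_v\leq z$. For each such $v$ this is a condition modulo $\ppp_v$, so we may insert it in the weight and apply Lemma \ref{lem:uniform} again. By Lemma \ref{lem:densities}(iii), the main term is multiplied by $O(q_v^{-2})$. As $Q$ is large, these main terms add up to at most $cB'\mathfrak S/2$. There are $O(z)$ error terms, and the lemma follows.
\end{proof}

\section{The proof of Theorem \ref{thm:general}}\label{sec:proof}

We parametrise the base by its universal torsor; see \cite[\S8]{Sal}. Thus there is an open subscheme $\widehat Y\subset\Aff^N$, with complement of codimension at least two, which is a torsor over $Y$ under a split subtorus $G\subset\mathbb G_m^N$ of dimension $\rho_Y$. The open torus of $Y$ is $\mathbb G_m^N/G$, and all of this is defined over $\ZZ$. We write $y(u)$ for the image of $u$, and call $u$ \emph{primitive} if $u\in\widehat Y(\OO_v)$ for all $v\notin S$. If $Y$ is a point, then $N=0$ and the next two lemmas are trivial.

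The cocharacter lattice $\mathcal L\subset\ZZ^N$ of $G$ contains a vector with positive coordinates, because $Y$ is complete. Hence, for some fixed $\eta>0$ and all large $T$, the set
\[
\mathcal A:=\{\alpha\in\mathcal L: T^\eta\leq2^{\alpha_i}\leq T\text{ for all }i\}
\]
satisfies
\begin{equation}\label{eq:A}
\sharp\mathcal A\gg(\log T)^{\rho_Y}.
\end{equation}

For $v\in S$, lift an interior point of $N_v$ to $(K_v^\times)^N$. At finite places we use a positive cocharacter to make the lift integral. The Chinese remainder theorem then gives a class $u^*$ modulo an ideal $\mathfrak s$ supported on $S$, on which $y(u)\in N_v$ and the $|u_i|_v$ are constant for every finite $v\in S$. At the archimedean places we choose a compact box $\mathcal K\subset((K\otimes\RR)^\times)^N$, with non-empty interior and edges parallel to an integral basis, that maps into $\prod_{v\mid\infty}N_v$. For $\alpha\in\mathcal A$ put
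\[
\mathcal B_\alpha:=\{u\in\OO_K^N: u\equiv u^*\bmod\mathfrak s,\ (2^{-\alpha_i}u_i)_i\in\mathcal K\}.
\]
Since $(2^{\alpha_i})_i\in G(K)$, the point $y(u)$ lies in $U(K)$ and satisfies (G1) for every $u\in\mathcal B_\alpha$.

\begin{lemma}[Heights on the base]\label{lem:base}
If $u\in\mathcal B_\alpha$ is primitive, then $H_Y(y(u))\ll\sharp\mathcal B_\alpha$. Each point of $Y(K)$ arises from $O(1)$ pairs $(\alpha,u)$ with $u\in\mathcal B_\alpha$ primitive.
\end{lemma}

\begin{proof}
The monomial $u_1\cdots u_N$ defines an anticanonical section. Its norm at $y(u)$ is $\asymp1$ for $v\in S$, and equals $|u_1\cdots u_N|_v$ for $v\notin S$. So
\[
H_Y(y(u))\ll|N_{K/\QQ}(u_1\cdots u_N)|\ll\sharp\mathcal B_\alpha.
\]
If $(\alpha',u')$ gives the same point, then $u'/u\in G(\OO_v)$ for $v\notin S$, and $|u_i'|_v=|u_i|_v$ for finite $v\in S$. Hence $u_i'/u_i$ is a unit of $\OO_K$, all of whose conjugates have modulus $\asymp2^{\alpha_i'-\alpha_i}$. This leaves $O(1)$ choices for $\alpha_i'$ and for the unit.
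\end{proof}

\begin{lemma}[Lattice point counting]\label{lem:lattice}
There are constants $\theta\in(0,1)$ and $\Lambda\geq1$ such that, for large $T$, all $\alpha\in\mathcal A$ and all $\vd$ with $\N\ddd\leq T^\theta$,
\[
\sum_{\substack{u\in\mathcal B_\alpha\text{ primitive}\\ y(u)\text{ good for }\vd}}\sigma_\vd(y(u))\gg\varphi^*(\ddd)^{\rho_Y}\tau(\vd)\,\sharp\mathcal B_\alpha.
\]
\end{lemma}

\begin{proof}
We may assume that $\tau(\vd)>0$. Let $w(u):=\sigma_\vd(y(u))$ if $u\in\widehat Y(\OO_v)$ for all $v\mid\ddd$, and $w(u):=0$ otherwise. By Lemma \ref{lem:densities}(i), $w$ is induced by a function on $(\OO_K/\ddd^C)^N$. The push-forward of Haar measure from $\widehat Y(\OO_v)$ to $Y(\OO_v)$ is $(1-1/q_v)^{\rho_Y}\tau_{Y,v}$. So the mean of this function is
\[
\overline w=\varphi^*(\ddd)^{\rho_Y}\tau(\vd),
\]
and $w\leq\N\ddd^{CN}\overline w$ because $w$ is non-negative.

The edges of the box defining $\mathcal B_\alpha$ have length $\gg T^\eta$. If $\mathfrak a$ is prime to $S$ and $\N\mathfrak a\leq T^{\eta/2}$, then splitting into classes modulo the integer $\N(\mathfrak{as})$ shows that each class modulo $\mathfrak a$ contains
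\[
\sharp\mathcal B_\alpha\,\N\mathfrak a^{-N}\big(1+O(T^{-\eta/2})\big)
\]
elements of $\mathcal B_\alpha$. Put $M:=T^{\eta/8}$ and take $\theta\leq\eta/(8C)$. Then $\sum_{u\in\mathcal B_\alpha}w(u)\sim\overline w\,\sharp\mathcal B_\alpha$. We give $\mathcal B_\alpha$ the probability measure proportional to $w$. Under this measure, $u$ is equidistributed with relative error $O(M^{-4})$ modulo any product of free primes of norm at most $M^2$. It suffices to show that, with probability at least $1/2$, the vector $u$ is primitive and $y(u)$ satisfies (G2), (G3) and (G4).

\emph{Primitivity and} (G2). Let $\widehat Z\subset\Aff^N$ be the union of the complement of $\widehat Y$ and the preimage of $Z$. It has codimension at least two, and we need $u$ to avoid it at every free place. For $q_v\leq M$ this fails with probability $O(q_v^{-2})$. As $Q$ is large, the total is at most $1/10$.

For $q_v>M$ we use Ekedahl's argument. Choose a non-zero polynomial $P_1$ over $\OO_K$ vanishing on $\widehat Z$, and a vector $\mathbf e\in\ZZ^N$ at which its leading form is non-zero. Since $\widehat Z+\Aff^1\mathbf e$ is not dense, there is also a non-zero polynomial $P_2$ over $\OO_K$ that vanishes on $\widehat Z$ and is invariant under translation along $\mathbf e$. Write each $u\in\mathcal B_\alpha$ in all possible ways as $u'+t\mathbf e$, with $t\in\ZZ$ and $1\leq t\leq T^\eta$. Then $u'$ lies in a box with $O(\sharp\mathcal B_\alpha)$ lattice points, of which a proportion $O(T^{-\eta})$ satisfy $P_2(u')=0$. For any other $u'$, there are $O(\log T)$ places dividing $P_2(u')$. If such a place has $q_v>M$, then its residue characteristic exceeds $M^{1/[K:\QQ]}$, and $P_1(u'+t\mathbf e)$ is a non-zero polynomial in $t$ modulo $\ppp_v$. It follows that the proportion of $u\in\mathcal B_\alpha$ that meet $\widehat Z$ at a place with $q_v>M$ is $\ll M^{-1/[K:\QQ]}\log T$. The probability of this event is larger by a factor $O(\N\ddd^{CN})$ at most, so it is $o(1)$ if $\theta$ is small enough.

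\emph{Condition} (G3). The complement in $\Aff^N$ of the preimage of $U$ is a hypersurface $P_3=0$, where $P_3$ has coefficients in $\OO_K$. It does not vanish on $\mathcal B_\alpha$, and $m_v(y(u))>0$ implies $\ppp_v\mid P_3(u)$. Put
\[
s_1(u):=\sum_{\substack{v\text{ free}\\ \ppp_v\mid P_3(u)}}q_v^{-1/2}.
\]
The places with $q_v>M$ contribute $O(M^{-1/2}\log T)$. The remaining part has expectation $\ll\sum_vq_v^{-3/2}\ll1$. Hence $s_1(u)\ll1$ outside an event of probability $1/10$, which gives (G3) for large $\Lambda$.

\emph{Condition} (G4). Assume that we are in case (b). The discriminant of $f$ is a unit on $U$. Multiplying its pull-back by a large even power of $P_3$, we obtain a polynomial $P_4$ over $\OO_S$ with the same zeros as $P_3$. It is not a square over $\overline K$, because $\overline K(\widehat Y)$ is purely transcendental over $\overline K(Y)$. Let $\xi_v(u)$ be the quadratic residue symbol of $P_4(u)$ at $v$. It equals $\chi_{y(u)}(v)$ if $\ppp_v\nmid P_3(u)$, and is zero otherwise. By the Lang--Weil estimate, it takes each of the values $\pm1$ on a proportion $\frac12+O(q_v^{-1/2})$ of $\FF_v^N$. So the second moment of
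\[
s_2(u):=\sum_{v\text{ free},\ q_v\leq M}\frac{\xi_v(u)}{q_v}
\]
is
\[
\ll\sum_vq_v^{-2}+\Big(\sum_vq_v^{-3/2}\Big)^2+M^{-4}(\log M)^2\ll1.
\]
Thus $s_2(u)\ll1$ outside another event of probability $1/10$. When $s_1(u)$ and $s_2(u)$ are both bounded,
\[
\sum_{q_v\leq M}\frac{\chi_{y(u)}(v)}{q_v}=\sum_{v\mid\ddd}\frac{\chi_{y(u)}(v)}{q_v}+O(1).
\]
The conductor of $\chi_{y(u)}$ has norm $M^{O(1)}$. Lemma \ref{lem:L} therefore gives (G4) for large $\Lambda$, unless $\chi_{y(u)}$ is trivial or is the one exceptional character.

Let $\chi$ be either of these two characters. If $\chi_{y(u)}=\chi$, then $\xi_v(u)\in\{0,\chi(v)\}$ at every free place, and this holds on at most two thirds of $\FF_v^N$. Since $\ddd$ has $O(\log T)$ prime factors, there are ten free places with $q_v\leq(\log T)^2$. So the two characters together have probability at most $2(2/3)^{10}+o(1)<1/10$.

The excluded events have total probability at most $4/10+o(1)$, as required.
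\end{proof}

The divisors $E_i$ provide the remaining logarithms.

\begin{lemma}\label{lem:mean}
For $x\geq2$ we have
\[
\sum_{\N\ddd\leq x}\varphi^*(\ddd)^{\rho_Y+1}\tau(\vd)\gg(\log x)^r,
\]
where the sum runs over the tuples $\vd$.
\end{lemma}

\begin{proof}
The left side is the sum of $\prod_{v\mid\ddd}g_v$ over the squarefree ideals $\ddd$ prime to $S$ with $\N\ddd\leq x$. Here, by Lemma \ref{lem:densities}(i),
\[
g_v:=\Big(1-\frac1{q_v}\Big)^{\rho_Y+1}\sum_{i=1}^r\tau_{X,v}(A_{i,v})=\sum_{i=1}^r\frac{c_i(v)}{q_v}+O(q_v^{-3/2}).
\]
Mertens's theorem in the fields $K_i$ gives, for $t\geq2$ and some constant $C_3\geq1$,
\[
\Pi(t):=\prod_{v\notin S,\ q_v\leq t}(1+g_v)\gg(\log t)^r,\qquad\sum_{v\notin S,\ q_v\leq t}g_v\log q_v\leq C_3\log t.
\]
We may assume that $x$ is large, and we take $t:=x^{1/(2C_3)}$. In the expansion of $\Pi(t)$, the terms with $\N\ddd>x$ satisfy $\log\N\ddd/\log x>1$. They therefore contribute at most
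\[
\frac{\Pi(t)}{\log x}\sum_{v\notin S,\ q_v\leq t}g_v\log q_v\leq\frac{\Pi(t)}2.\qedhere
\]
\end{proof}

We can now prove Theorem \ref{thm:general}. Let $T:=B^\delta$ for a small $\delta>0$. Let $z$ be a fixed power of $T$ that exceeds both $T$ and $\mathrm{ht}(y(u))$, for all $\alpha\in\mathcal A$ and $u\in\mathcal B_\alpha$. Consider the triples $(\alpha,\vd,u)$ such that $\alpha\in\mathcal A$, $\N\ddd\leq T^\theta$, the vector $u\in\mathcal B_\alpha$ is primitive and $y(u)$ is good for $\vd$. There are at most $T^{O(1)}$ of them.

A point $x$ counted by $N_{\vd,z}(y(u),B)$ determines $\vd$, because the sets $A_{i,v}$ are disjoint and every prime factor of $\ddd$ has norm at most $z$. By Lemma \ref{lem:base}, it determines $(\alpha,u)$ up to $O(1)$ possibilities. Hence
\[
N(X,\Omega,B)\gg\sum_{(\alpha,\vd,u)}N_{\vd,z}(y(u),B).
\]
We apply Lemma \ref{lem:fibre} to each term. The error terms add up to $O(T^{O(1)}B^{1-\beta})$, which is $o(B)$ if $\delta$ is small enough. By Lemmas \ref{lem:base} and \ref{lem:lattice}, the main terms add up to
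\[
\gg B\sum_{\alpha\in\mathcal A}\ \sum_{\N\ddd\leq T^\theta}\varphi^*(\ddd)^{\rho_Y+1}\tau(\vd).
\]
By \eqref{eq:A} and Lemma \ref{lem:mean}, this is $\gg B(\log B)^{\rho_Y+r}$. In view of \eqref{eq:picard}, the theorem follows. \qed

\end{document}
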